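\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{The growth gap for residually soluble groups\\ and for groups acting on rooted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finitely generated residually soluble group of growth at most
$\exp(Cn^{\beta})$, where $\beta<1/2$, is virtually nilpotent. The same holds
for finitely generated groups acting faithfully on a rooted tree of bounded
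valency. This proves Grigorchuk's Gap Conjecture in both classes for every
exponent below the conjectured value $1/2$.
\end{abstract}

\section{Introduction}

Let $G$ be a group with a fixed finite generating set. Write $|g|$ for word
length, and $\gamma(n)$ for the number of elements of length at most $n$. We
say that $G$ has \emph{growth exponent at most }$\beta$ if, for some constant $C$,
\begin{equation}
\gamma(n)\leq\exp(Cn^{\beta})\quad\forall n\geq1. \label{growth}
\end{equation}
Groups of polynomial growth are virtually nilpotent by Gromov's theorem [11],
while Grigorchuk [7] found infinite torsion groups satisfying (\ref{growth})
with $\beta<1$. His \emph{Gap Conjecture with parameter }$\beta$, denoted
$C(\beta)$, asserts that a group growing strictly more slowly than
$\exp(n^{\beta})$ is virtually nilpotent; see [9] and [10] for its history. The
value originally proposed is $\beta=1/2$, on the strength of the following
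result of Grigorchuk [8] and of Lubotzky and Mann [19]:

\begin{itemize}
\item $C(1/2)$ \emph{holds for residually nilpotent groups.}
\end{itemize}

The proof uses graded group algebras in a single characteristic, and it has not
been known whether one can come close to this exponent for residually
\emph{soluble} groups. Wilson [24], [25] obtained the exponent $1/6$ for this
class. The best result to date is that of Eberhard and Maini [4]:

\begin{itemize}
\item $C(\beta)$ \emph{holds for residually soluble groups when} $\beta<1/4$.
\end{itemize}

Our first result covers the whole range below $1/2$.

\begin{theorem}
\label{sol}A finitely generated residually soluble group of growth exponent at
most $\beta<1/2$ is virtually nilpotent.
\end{theorem}

Non-abelian composition factors can be allowed, provided they are of bounded
size. Let $\X_{b}$ be the class of finite groups whose non-abelian composition
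factors all have order at most $b$.

\begin{theorem}
\label{main}Let $G$ be a finitely generated group that is residually $\X_{b}$
for some $b$. If $G$ has growth exponent at most $\beta<1/2$ then $G$ is
virtually nilpotent.
\end{theorem}

\noindent We do not prove the limiting case $C(1/2)$, which remains open for
these groups.

\bigskip

\textbf{Applications to groups acting on trees}

\medskip

Eberhard, Maini, Sabatini and Tracey [5] proved $C(\beta(d))$ for groups acting
faithfully on the $d$-regular rooted tree. Their exponent $\beta(d)$ is at most
$1/30$, and for large $d$ they obtain $(\log d)^{-4}$. The group induced on any
level of such a tree belongs to $\X_{d!}$, so Theorem \ref{main} removes the
dependence on $d$.

\begin{corollary}
Let $G$ be a finitely generated group acting faithfully on a rooted tree of
bounded valency. If $G$ has growth exponent at most $\beta<1/2$ then $G$ is
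virtually nilpotent.
\end{corollary}

\noindent This covers all finitely generated self-similar groups over a finite
alphabet, and in particular all groups generated by finite automata. (The
results of [5] also allow simple factors of bounded Lie rank and unbounded
order, with a small exponent. We do not treat those.)

\bigskip

\textbf{The finite theorem}

\medskip

Call a finite group $Q$ \emph{basic} if it has trivial Frattini subgroup and a
unique minimal normal subgroup $V$. Write $N(Q)$ for the composition length of
$V$. A group with a given generating set satisfies \emph{hypothesis}
$\mathcal{M}(\kappa)$, where $\kappa\geq1$, if the normal closure of each
element $y$ is generated by conjugates of $y$ of length at most $\kappa|y|$.

\begin{theorem}
\label{fin}Let $Q\in\X_{b}$ be a basic group with a generating set satisfying
$\mathcal{M}(\kappa)$, and let $\eps>0$. If $N=N(Q)$ is large enough in terms
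of $b$, $\kappa$ and $\eps$, then some minimal normal subgroup of $V$ contains
a non-trivial element of length at most $N^{1+\eps}$.
\end{theorem}

\noindent For soluble $Q$, the descent by commutators in [4] reaches $V$ at
length about $N^{3}$, and this accounts for the exponent $1/4$.

Our starting point is an idea of Pyber and Segal [22, \S2]. They observe that a
transitive soluble group of degree $q$ has exponent less than $q^{4}$. Together
with Suprunenko's description of primitive linear groups, this lets them control
the primitive quotients of a soluble group with polynomial index growth, and
hence the whole group modulo its Frattini subgroup. In the setting of word
growth we cannot afford to raise an element to the power $q^{4}$. However, the
exponent bound also shows that only $q^{o(1)}$ \emph{cycle lengths} occur, and
each of them is at most $q$. A commutator built from the corresponding powers
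then has almost linear length. Most of the work goes into making this
commutator non-trivial.

We use several other known ideas. The reduction of the growth problem to the
ranks of self-centralizing chief factors is Wilson's [24]. The derivation of
$\mathcal{M}(\kappa)$ below is the extension of Milnor's lemma found in [4].
Balanced commutators of powers are a standard source of short laws [3], [18].
The classification of finite simple groups enters through results quoted in
Section \ref{prelim}.

\bigskip

\textbf{Deduction of Theorems \ref{sol} and \ref{main}.}

\medskip

Suppose that $G$ satisfies (\ref{growth}) with $0<\beta<1/2$, and put
$\alpha=\beta/(1-\beta)<1$. Every quotient of $G$ satisfies (\ref{growth}) with
the same $C$. In such a quotient, let $y_{1},\ldots,y_{k}$ have length at most
$l$, with $y_{i}\notin\langle y_{1},\ldots,y_{i-1}\rangle$ for each $i$. Their
$2^{k}$ ordered subproducts are distinct, so $2^{k}\leq\exp(C(kl)^{\beta})$. Thus
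\begin{equation}
k\leq C_{1}l^{\alpha} \label{chain}
\end{equation}
where $C_{1}=C_{1}(C,\beta)$. Given $y\neq1$, put
$H_{i}=\langle y^{g}:|g|\leq i\rangle$ and let $k$ be least with
$H_{k}=H_{k+1}$. Then $H_{k}$ is the normal closure of $y$, and
$k\leq C_{1}(|y|+2k)^{\alpha}$. Hence either $k\leq|y|$ or $k$ is bounded. So
$G$ and all its quotients satisfy $\mathcal{M}(\kappa)$ for a single $\kappa$.

Let $Q\in\X_{b}$ be a basic quotient of $G$, and choose $\eps>0$ with
$(1+\eps)\alpha<1$. Suppose $N=N(Q)$ is large, and take the element given by
Theorem \ref{fin}. Its conjugates of length at most $\kappa N^{1+\eps}$ generate
$V$. They include a basis of $V$ if $V$ is abelian, and an element of each
simple factor otherwise. Now (\ref{chain}) gives
$N\leq C_{1}(\kappa N^{1+\eps})^{\alpha}$. Therefore $N(Q)\leq N_{1}$ for some
$N_{1}$ independent of $Q$.

Those $Q$ with non-abelian socle now have bounded order, so their kernels
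intersect in a subgroup $G_{0}$ of finite index in $G$. Let
$\overline{G}\in\X_{b}$ be a quotient of $G$. The image of $G_{0}$ centralizes
every non-abelian chief factor of $\overline{G}$, so it is soluble. A primitive
quotient of $\overline{G}$ either has trivial soluble radical or is basic with
abelian socle. By Zassenhaus's theorem there exists $d$ such that soluble linear
groups of degree at most $N_{1}$ have derived length less than $d$. It follows
that $D=G_{0}^{(d)}$ maps into the Frattini subgroup of $\overline{G}$, which is
nilpotent.

If $G$ is residually $\X_{b}$, then $D$ is therefore residually nilpotent. It is
finitely generated, by $\mathcal{M}(\kappa)$ and induction along the derived
series of $G_{0}$. So $D$ is virtually nilpotent by [8], [19]. Hence $G$ is
virtually soluble, and the Milnor--Wolf theorem [21], [26] gives Theorem
\ref{main}.

If $G$ is residually soluble, its soluble quotients are virtually nilpotent by
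Milnor--Wolf, and so residually finite. Thus $G$ is residually finite-soluble,
and Theorem \ref{sol} follows.

\section{Finite groups\label{prelim}}

From now on all groups are finite. We fix $b\geq2$ and write $\X=\X_{b}$; this
class is closed under subgroups and quotients. Implied constants may depend on
$b$. Groups act on the right, and $\ex(W)$ is the exponent of $W$. A group is
\emph{semisimple} if it is a direct product of non-abelian simple groups. We
write $\sigma(W)$ for the least normal subgroup with semisimple quotient, and
put $\theta(W)=\sigma(W^{\prime})$.

In a basic group $Q$ we have $\mathrm{C}_{Q}(V)\leq V$, and $V$ is the only
non-trivial normal subgroup that is nilpotent or semisimple. If $V$ is abelian
it has a complement. We often use Schreier's lemma: a subgroup with coset
representatives of length at most $r$ is generated by elements of length at most
$2r+1$.

\begin{proposition}
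\label{known}\emph{(i) ([1])} A primitive $\X$-group of degree $q$ has order
$q^{O(1)}$.\newline
\emph{(ii) ([2], Theorem 1.4)} A transitive $\X$-group of degree $q$ has
diameter at most $\exp(O(\log^{3}q))$ with respect to any generating set.\newline
\emph{(iii) ([6])} A soluble group of order at most $D$, where $D\geq16$, has
derived length $O(\log\log D)$.\newline
\emph{(iv) ([14], [12])} A soluble group whose Sylow $p$-subgroups have exponent
$p^{a}$ has $p$-length at most $2a+1$.\newline
\emph{(v) ([16])} If each element order in a soluble group $W$ has at most $k$
prime divisors, then $|W|$ has $O(k)$ prime divisors.\newline
\emph{(vi)} If $T$ is non-abelian simple then $\mathrm{Out}(T)$ is soluble
(Schreier's conjecture), and every coset of $\mathrm{Inn}(T)$ in
$\mathrm{Aut}(T)$ contains an element of even order \emph{([13])}.\newline
\emph{(vii) ([20]; see also [5], \S4)} Let $J\leq\mathrm{GL}_{a}(\mathbb{F}_{p})$
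be irreducible and primitive, let $A$ be a maximal abelian normal subgroup, and
put $C=\mathrm{C}_{J}(A)$. Then $A$ is cyclic, $|J:C|\leq a$, and
$F^{\ast}(C)/A$ is the direct product of an abelian group of order at most
$a^{2}$ and at most $\log_{2}a$ non-abelian simple groups.
\end{proposition}

Part (i) of the next result is [22, Corollary 2.2], extended to $\X$.

\begin{corollary}
\label{exp}\emph{(i)} There is $c_{0}=c_{0}(b)\geq1$ such that a transitive
$\X$-group of degree $q$ has exponent at most $q^{c_{0}}$.\newline
\emph{(ii)} If $W\in\X$ has order at most $D$, where $D\geq16$, then
$\theta^{i}(W)=1$ for some $i=O(\log\log D)$.
\end{corollary}

\begin{proof}
A transitive group embeds in an iterated wreath product of primitive sections
whose degrees $q_{j}$ have product $q$. So (i) follows from Proposition
\ref{known}(i).

Call the least $i$ with $\theta^{i}(W)=1$ the depth of $W$. The operator
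$\theta$ commutes with epimorphisms, and $\theta(M)\leq\theta(W)$ when
$M\vartriangleleft W$. Hence depth is subadditive in extensions, and the depth
of a subdirect product is the largest depth of a factor. The depth of $W$ is at
most $\log_{2}|W|$. By the first paragraph, a transitive $\X$-group of degree
$q$ has depth $\sum O(\log q_{j})=O(\log q)$, and the same bound follows for
intransitive groups.

Now let $R$ be the soluble radical of $W$. The socle of $W/R$ has at most
$\log_{2}D$ simple factors, and the kernel of the action on these factors is
soluble modulo the socle. Apply the bound just proved, together with Proposition
\ref{known}(iii).
\end{proof}

\begin{lemma}
\label{basic}Let $Q\in\X$ be basic and put $N=N(Q)$.\newline
\emph{(i)} $Q$ acts faithfully on a disjoint union
$\Omega=\bigcup_{x\in X}\Omega_{x}$, permuting the sets $\Omega_{x}$
transitively. Here $|X|\leq N$, the socle $V$ acts trivially on $X$, and the
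group induced on $\Omega_{x}$ by its stabilizer has a metabelian normal subgroup
of index at most $\exp(O(\log^{2}2N))$.\newline
\emph{(ii)} If $V$ is abelian, $Q$ has a faithful permutation representation of
degree at most $\ex(Q)^{2}\exp(O(\log^{2}2N))$.
\end{lemma}

\begin{proof}
If $V$ is non-abelian, take the $\Omega_{x}$ to be its simple factors. Otherwise
$Q=V\rtimes Q_{0}$. Let $V=\bigoplus_{x\in X}V_{x}$ be a system of imprimitivity
for $Q_{0}$ with $|X|$ maximal, and put
$\Omega_{x}=V/\bigoplus_{x^{\prime}\neq x}V_{x^{\prime}}$, with the affine
action. The action on $\Omega$ is faithful because $V$ acts non-trivially. The
group induced on $\Omega_{x}$ is $V_{x}\rtimes J$, where $J$ is irreducible and
primitive of degree $a\leq N$.

Use the notation of Proposition \ref{known}(vii), with $F=F^{\ast}(C)$ and
$f=|F:A|=a^{O(1)}$. Since $\mathrm{C}_{C}(F)=\mathrm{Z}(F)=A$, we have
\[
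|C:A|\leq|\mathrm{Aut}(F/A)|\cdot|\mathrm{Hom}(F/A,A)|\leq f^{1+\log_{2}f}.
\]
So $|J:A|\leq\exp(O(\log^{2}2N))$, which gives (i).

For (ii), let $U$ be a hyperplane of $V$ containing every $V_{x^{\prime}}$ with
$x^{\prime}\neq x$. The subgroup $U\mathrm{N}_{Q_{0}}(U)$ is core-free, of index
at most $|V:U|\,|X|\,|J|$. Both $|V:U|$ and $|A|$ are at most $\ex(Q)$.
\end{proof}

\begin{lemma}
\label{transnormal}Let $\Gamma\in\X$ be a permutation group of degree $q$ with a
transitive normal subgroup $F$.\newline
\emph{(i)} If $F$ is semisimple then $|\Gamma|\leq\exp(O(\log^{2}q))$.\newline
\emph{(ii)} If $F$ is nilpotent then $\Gamma$ has a transitive nilpotent normal
subgroup of index at most $q^{\log_{2}q}$.
\end{lemma}

\begin{proof}
(i) Choosing simple factors of $F$ so that each enlarges the orbits, we find at
most $\log_{2}q$ of them with transitive product. The centralizer of a
transitive group has order at most $q$. Hence $|F|=q^{O(1)}$ and
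$|\Gamma|\leq q\,|\mathrm{Aut}(F)|\leq q\,|F|^{\log_{2}|F|}$.

(ii) The group $\Gamma$ embeds in the product, over primes $p$, of the groups it
induces on the set of orbits of the Hall $p^{\prime}$-subgroup of $F$. So we may
assume that $F$ is a $p$-group, and $q=p^{a}$, and we must bound the index of
$\mathrm{O}_{p}(\Gamma)$. Fix a point $x$. Taking successive normalizers and
refining, we get a $\Gamma_{x}$-invariant chain
$F_{x}=F_{0}\vartriangleleft F_{1}\vartriangleleft\cdots\vartriangleleft F_{r}=F$
with elementary abelian factors. Let $C$ be the kernel of the action of
$\Gamma_{x}$ on these factors. If $g\in C$ is a $p^{\prime}$-element, coprime
action gives $F=F_{x}\mathrm{C}_{F}(g)$. Then $g$ fixes every point, so $g=1$.
Thus $FC$ is a normal $p$-subgroup of $\Gamma=F\Gamma_{x}$, of index at most
$|\mathrm{GL}_{a}(\mathbb{F}_{p})|\leq q^{a}$.
\end{proof}

The last lemma of this section adapts the augmentation ideal argument of [8].

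\begin{lemma}
\label{pgroup}Let $P=\langle Y\rangle$ be a $p$-group acting on $q$ points.
Given $s\in P$ and $j\geq1$ points, some word in $Y$ of length less than $jq$
agrees with $s$ on these points.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\mathbb{F}_{p}P$. The permutation module is
annihilated by $I^{q}$, so its $j$th tensor power is annihilated by $I^{jq}$.
Modulo $I^{jq}$, the words of length less than $jq$ span $\mathbb{F}_{p}P$. Thus
for a $j$-tuple $\xi$, the basis vector $\xi^{s}$ is a linear combination of basis
vectors $\xi^{w}$ with $w$ such a word. It must equal one of them.
\end{proof}

\section{Products of few conjugates}

A \emph{normal generating set} $Y$ will mean a generating set closed under
conjugation and inversion. We write $|g|_{Y}$ for the corresponding length.

The next lemma lifts a solution through abelian layers by means of commutators,
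in the spirit of [23]. Its counting step is related to the fact that a cycle
length occurring in a group of degree $q$ occurs in a proportion at least $1/q$
of its elements (compare [15]). It is important that the bound in (ii) does not
involve the lengths of the cycles.

\begin{lemma}
\label{few}Let $S$ be a soluble permutation group of degree at most $q$, where
$q\geq2$, with normal generating set $Y$. Let $s\in S$. Assume either that
$s\in S^{\prime}$, or that the image of $Y$ in $S/S^{\prime}$ is a union of
subgroups.\newline
\emph{(i)} Given $j$ points, some $g\in S$ with $|g|_{Y}=O(j\log^{2}q)$ agrees
with $s$ on these points.\newline
\emph{(ii)} Given $j$ cycles of $s$, some $g\in S$ with $|g|_{Y}=O(j\log^{2}q)$
has cycles of the same lengths.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Call an abelian normal section $M/\overline{M}$ of $S$
\emph{good} if it is generated by subgroups all of whose elements have
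representatives of $Y$-length at most $4$. In that case, if
$\overline{M}\leq B\leq M$, then $M/B$ is the product of the images of at most
$\log_{2}|M:B|$ of these subgroups. So each coset of $B$ in $M$ contains an
element of $Y$-length at most $4\log_{2}|M:B|$.

Let $A=[A_{0},S]$ where $A_{0}\vartriangleleft S$. The three factors of
\[
A\geq[A,S]\geq A^{\prime}\geq[A^{\prime},S]
\]
are good. Indeed, they are generated respectively by the images of the
homomorphisms
\[
t\mapsto[t,y]\ \ (t\in A_{0}),\qquad t\mapsto[t,y]\ \ (t\in A),\qquad
t\mapsto[t,[t_{0},y]]\ \ (t\in A),
\]
where $y\in Y$ and $t_{0}\in A_{0}$. Start with $A_{0}=S$, and repeat with
$A^{\prime}$ in place of $A_{0}$. By Proposition \ref{known}(iii) we obtain a
series from $S^{\prime}$ to $1$ with $O(\log q)$ good factors. Under the second
hypothesis $S/S^{\prime}$ is also good. In either case we have such a series
whose top term contains $s$.

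\medskip

\textbf{Step 2.} For (i), let $\xi$ be the tuple of given points. Suppose that
$\xi^{g}$ lies in the $M$-orbit of $\xi^{s}$; for the top term $M$ this holds
with $g=1$. Say $\xi^{gv_{0}}=\xi^{s}$ with $v_{0}\in M$. Let $\overline{M}$ be
the next term, and let $B$ be the product of $\overline{M}$ and the stabilizer
of $\xi^{s}$ in $M$. Then $|M:B|\leq q^{j}$. For any $v\in v_{0}B$, the tuple
$\xi^{gv}$ lies in the $\overline{M}$-orbit of $\xi^{s}$. By Step 1 we may take
$|v|_{Y}\leq4j\log_{2}q$, and (i) follows.

\medskip

\textbf{Step 3.} For (ii), let $\xi_{0}$ list all the points of the given
cycles. Then $\xi_{0}^{s}=\tau\xi_{0}$ for a permutation $\tau$ of the
coordinates having $j$ cycles, and $\tau$ commutes with the action of $S$ on
tuples. Say that $g$ is a \emph{solution modulo }$M$ if $\xi^{gv_{0}}=\tau\xi$
for some $v_{0}\in M$ and some $\xi$ in the $S$-orbit of $\xi_{0}$. The identity
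is a solution modulo the top term, and we require a solution modulo $1$.

Given $g$, $v_{0}$ and $\xi$ as above, put $g_{0}=gv_{0}$ and let $U$ be the
stabilizer of $\xi$ in $M$. Then $g_{0}$ normalizes $U$. Put
$B=[g_{0},M]U\overline{M}$. For $u\in M$, the element $g_{0}^{u}=g_{0}[g_{0},u]$
maps $\xi^{u}$ to $\tau\xi^{u}$. Since $M/\overline{M}$ is abelian, it follows
that every element of $g_{0}B$ is a solution modulo $\overline{M}$. As in Step 2,
it now suffices to prove that $|M:B|\leq q^{j}$.

The index $|M:B|$ equals the number of fixed points of $g_{0}$ on the abelian
group $M/U\overline{M}$. A fixed coset $uU\overline{M}$ gives an
$\overline{M}$-orbit $\omega=\xi^{u\overline{M}}$ with
$\omega^{g_{0}}=\tau\omega$, and distinct cosets give distinct orbits. Choose
$v\in\overline{M}$ uniformly at random. Each tuple $\zeta$ in such an orbit
$\omega$ satisfies $\zeta^{g_{0}v}=\tau\zeta$ with probability $1/|\omega|$. So
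the expected number of tuples satisfying this equation is at least $|M:B|$. But
for fixed $v$ such a tuple is determined by $j$ of its entries, so there are at
most $q^{j}$ of them.
\end{proof}

\begin{lemma}
\label{simple}Let $Y$ be a normal generating set of $P\in\X$, and let $T$ be a
simple factor of a non-abelian minimal normal subgroup of $P$. Then
$|t|_{Y}\leq4b$ for all $t\in T$.
\end{lemma}

\begin{proof}
Some $y\in Y$ does not centralize $T$. If $y$ normalizes $T$, some $[t,y]$ is a
non-trivial element of $T$. If not, $[[t,y],t^{\prime}]=[t^{-1},t^{\prime}]$ for
all $t,t^{\prime}\in T$. So $T$ has a non-trivial element of $Y$-length at most
$4$. Its $T$-conjugates generate $T$, and $|T|\leq b$.
\end{proof}

Let $\delta_{j}$ be the $j$th derived word in $2^{j}$ variables: $\delta_{0}(x)=x$,
and $\delta_{j+1}$ is the commutator of two copies of $\delta_{j}$ on disjoint
sets of variables. Each variable occurs $2^{j}$ times in $\delta_{j}$. The
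\emph{height} $h(R)$ of a group $R$ is the least length of a normal series in
which each factor is nilpotent or semisimple.

\begin{proposition}
\label{nonvan}There is $c_{1}=c_{1}(b)$ with the following property. Let
$S\in\X$ be transitive of degree $q$, let $R\vartriangleleft S$, and let $Z$ and
$Y$ be normal generating sets of $S$ and $R$ respectively. Let $E\geq3$, let
$k=2^{j}\leq E$, and let $e_{1},\ldots,e_{k}$ be positive integers not exceeding
$E$. If $h(R)>c_{1}\log^{3}E$ then
\begin{equation}
\delta_{j}\left([a_{1},z^{e_{1}}]^{u_{1}},\ldots,[a_{k},z^{e_{k}}]^{u_{k}}\right)\neq1
\label{word}
\end{equation}
for some $z\in S$ and $a_{\nu},u_{\nu}\in R$ with
\[
|z|_{Z}=O(\log^{5}q),\qquad|a_{\nu}|_{Y},\ |u_{\nu}|_{Y}=O(k\log^{4}q).
\]
\end{proposition}

\begin{proof}
We shall work in a characteristic subgroup $A$ of $R$ with $[A,R]=A$. Put
$Y_{A}=\{[t,y]^{\pm1}:t\in A,\ y\in Y\}$, and define $Z_{A}$ likewise. Both are
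normal generating sets of $A$ whose images in $A/A^{\prime}$ are unions of
subgroups. Their elements have $Y$-length, respectively $Z$-length, at most $2$.

Put $n=\lfloor\log_{2}E\rfloor+2$. Recall that the non-soluble length of a group
is the least number of semisimple factors in a normal series whose other factors
are soluble (see [17]).

\medskip

\textbf{Case 1.} \emph{$R$ has non-soluble length at least $n$.} Let $A$ be the
last term of the derived series of $R$. Modulo its soluble radical, an insoluble
group is a subdirect product of basic groups with non-abelian socle, and one of
these has the same non-soluble length. In such a basic group, the kernel of the
action on the simple factors of the socle has non-soluble length $1$. So there
are epimorphisms
\[
A\rightarrow P_{n}\rightarrow\cdots\rightarrow P_{1}\rightarrow P_{0}=1
\]
where, for $i\geq1$, the group $P_{i}$ is basic with non-abelian socle, and
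$P_{i}\rightarrow P_{i-1}$ factors through the action on the set $\Xi_{i}$ of
simple factors of that socle.

We construct $z_{i}\in A$ with $|z_{i}|_{Z}\leq8bi$ whose order in $P_{i}$ is
divisible by $2^{i}$. Take $z_{0}=1$. Given $z_{i-1}$, it has a cycle on
$\Xi_{i}$ of length $\ell$ divisible by $2^{i-1}$. Let $T$ lie on this cycle. As
$t$ runs through $T$, the automorphism of $T$ induced by $(tz_{i-1})^{\ell}$ runs
through a coset of $\mathrm{Inn}(T)$. By Proposition \ref{known}(vi) it has even
order for some $t$. Lift this $t$ to $A$ using Lemma \ref{simple}, and put
$z_{i}=tz_{i-1}$.

Let $z=z_{n-1}$. Since $2^{n-1}\leq\ex(S)\leq q^{c_{0}}$, we have
$|z|_{Z}=O(\log q)$. Also $z$ has a cycle on $\Xi_{n}$ of length at least
$2^{n-1}>E$. If $T$ lies on this cycle and $t\in T$, then $[t,z^{e_{\nu}}]$ lies
in the socle of $P_{n}$ and has $T$-component $t^{-1}$. As $T$ is perfect, we
obtain (\ref{word}) with $u_{\nu}=1$ and with the $a_{\nu}$ mapping to suitable
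elements of $T$. By Lemma \ref{simple} we may take $|a_{\nu}|_{Y}\leq8b$.

\medskip

\textbf{Case 2.} \emph{$R$ has non-soluble length less than $n$.} Then some
characteristic subgroup of $R$ has a soluble quotient of Fitting height at least
$h(R)/n-1$. Let $A$ be the nilpotent residual of this subgroup. It has a soluble
quotient of Fitting height $f\geq h(R)/n-2$. A quotient of least order with given
Fitting height is basic, so there are epimorphisms
\[
A\rightarrow P_{f}\rightarrow\cdots\rightarrow P_{1}
\]
with $P_{i}$ basic and soluble of Fitting height $i$. Each $P_{i}$ is a section
of $S$, so $\ex(P_{i})\leq q^{c_{0}}$ and $N(P_{i})\leq q^{2}$. By Lemma
\ref{basic}(ii), $P_{i}$ is a permutation group of degree at most
$\exp(O(\log^{2}q))$.

If the socle of $P_{i}$ is a $p$-group, factoring it out lowers the $p$-length.
So the sum of the $p$-lengths of $P_{i}$ over all primes is at least $i$. If all
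element orders in $P_{i}$ are at most $E$, parts (iv) and (v) of Proposition
\ref{known} give $i=O(\log^{2}E)$. Hence, for $c_{1}$ large enough, $f-j\geq2$
and $P_{f-j}$ has an element of order greater than $E$. This order is at most
$q^{c_{0}}$, so it is the least common multiple of $O(\log q)$ cycle lengths.
Lemma \ref{few}(ii) now provides $z\in A$ with $|z|_{Z}=O(\log^{5}q)$ whose order
in $P_{f-j}$ exceeds $E$.

Since $P_{f-j}$ has trivial centre, each of the normal subgroups
$R_{\nu}=[A,z^{e_{\nu}}]$ of $A$ has non-trivial image in $P_{f-j}$. If two
normal subgroups of $A$ have non-trivial images in $P_{i}$, then their images in
$P_{i+1}$ properly contain the socle, and so do not commute. Therefore
$\delta_{j}(R_{1},\ldots,R_{k})$ has non-trivial image in $P_{f}$. This subgroup
is generated by the elements on the left of (\ref{word}) with
$a_{\nu},u_{\nu}\in A$. So one of these elements moves some point $x$ in the
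permutation representation of $P_{f}$.

Follow the path of $x$ under this word. It uses the values of each $a_{\nu}$ and
each $u_{\nu}$ at no more than $2k$ points. By Lemma \ref{few}(i), we may replace
each of them by an element of $Y$-length $O(k\log^{4}q)$ without changing the
path.
\end{proof}

\section{Reductions}

For the rest of the paper, $Q$, $V$ and $N$ are as in Theorem \ref{fin}, and $X$
and $\Omega$ are as in Lemma \ref{basic}. We assume that $N$ is large, and put
\[
\lambda=\log N,\qquad\mu=\lceil\log\lambda\rceil,\qquad\Lambda=\exp(\mu^{3}).
\]
Implied constants may now depend on $\kappa$ as well.

Let $\NN$ be the set of non-trivial normal subgroups of $Q$; they all contain
$V$. For $H\in\NN$, let $n(H)$ be the number of orbits of $H$ on $X$. Let $L(H)$
be the least $l$ such that $H$ is generated by elements of length at most $l$.
By $\mathcal{M}(\kappa)$, the normal closure $H$ of an element $y\neq1$ has
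$L(H)\leq\kappa|y|$. Also
\[
H\in\NN,\ H\neq V\quad\Longrightarrow\quad H^{\prime}\in\NN\ \text{ and }\
L(H^{\prime})\leq4\kappa L(H).
\]

The method used in (i) below, isolating a simple factor by commutators, is
familiar from [2].

\begin{lemma}
\label{semi}Let $H\in\NN$, and suppose that
$H/\sigma(H)=T_{1}\times\cdots\times T_{s}$ with $s\geq1$ and each $T_{i}$
simple.\newline
\emph{(i)} Some $y\in H$ of length $O(\lambda^{2})L(H)$ has exactly one
non-trivial coordinate.\newline
\emph{(ii)} If $H\neq V$, then $\sigma(H)$ contains a non-trivial element of
length $O(\lambda^{2})L(H)$.
\end{lemma}

\begin{proof}
Lemma \ref{basic}(i) shows that $s=O(N^{2})$. In this proof, words are taken in
generators of $H$ of length at most $L(H)$. The \emph{support} of an element is
the set of its non-trivial coordinates.

(i) Let $\Sigma$ be a set of at least two indices. We claim that some word of
bounded length has support meeting $\Sigma$ in a non-empty set of size at most
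$|\Sigma|/2$. Choose $i\in\Sigma$ with $|T_{i}|$ maximal, and $j\neq i$ in
$\Sigma$. Some $b^{2}$ or fewer generators generate a subgroup $U$ of
$H/\sigma(H)$ that projects onto $T_{i}\times T_{j}$. Being a subdirect product
of groups of order at most $b$, with boundedly many generators, $U$ has bounded
order.

Let $U_{k}$ be the kernel of the $k$th projection of $U$, and put
$\Sigma_{1}=\{k\in\Sigma:U_{k}=U_{i}\}$. If $k\in\Sigma\smallsetminus\Sigma_{1}$
then $U_{k}\nleq U_{i}$ by the choice of $i$, so $U_{k}$ projects onto $T_{i}$.
Since $T_{i}$ is perfect, the intersection of these $U_{k}$ also projects onto
$T_{i}$. Take an element of this intersection with non-trivial $i$th coordinate,
and an element of $U_{i}$ with non-trivial $j$th coordinate. Their supports meet
$\Sigma$ in disjoint non-empty sets, and the claim follows.

Thus there are $O(\lambda)$ words of bounded length whose supports intersect in
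a single index $i$. If $u$ and $v$ have non-trivial $i$th coordinates, then so
does $[u,v^{g}]$ for some word $g$ of length at most $b$. The support of this
commutator lies in the supports of both $u$ and $v$. Combine our words in this
way along a balanced binary tree to obtain $y$.

(ii) The normal closure $M$ of $y$ in $Q$ is generated by conjugates of $y$ of
length at most $l=\kappa|y|$. Each of these has a one-point support. Let $M_{i}$
be generated by those with support $\{i\}$. Suppose that $\sigma(H)$ has no
non-trivial element of length at most $4bl$. Then $[M_{i},M_{j}]=1$ for
$i\neq j$, and $M_{i}\cap\sigma(H)=1$ by Schreier's lemma. Hence
$M\cap\sigma(H)=1$. But $\sigma(H)\neq1$ since $H\neq V$, so this intersection
contains $V$, a contradiction.
\end{proof}

\begin{corollary}
\label{flat}Each $H\in\NN$ contains some $H^{\flat}\in\NN$ with
$L(H^{\flat})\leq\Lambda L(H)$, such that either $H^{\flat}=V$ or $H^{\flat}$
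lies in the kernel of every homomorphism from $H$ to a group of order at most
$\exp(\lambda^{3})$.
\end{corollary}

\begin{proof}
Passing to the derived group and using Lemma \ref{semi}(ii), we get from $H$ to a
member of $\NN$ that equals $V$ or lies in $\theta(H)$. This multiplies $L$ by
$O(\lambda^{2})$. By Corollary \ref{exp}(ii) it suffices to do this $O(\mu)$
times, and the total factor is $\exp(O(\mu^{2}))\leq\Lambda$.
\end{proof}

A \emph{system} will mean a $Q$-invariant partition of $X$. A subgroup
\emph{fixes} a system if it stabilizes every part; thus $V$ fixes every system.
If $\B^{\prime}$ refines $\B$, the stabilizer in $Q$ of a part of $\B$ induces a
transitive group $\Gamma(\B,\B^{\prime})$ on the $|\B^{\prime}|/|\B|$ parts of
$\B^{\prime}$ inside it. Proposition \ref{known}(i) and Lemma \ref{basic}(i) give
two consequences of Corollary \ref{flat}.

\begin{itemize}
\item If $H$ fixes $\B$ and $\Gamma(\B,\B^{\prime})$ is primitive, then
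$H^{\flat}$ fixes $\B^{\prime}$.

\item If $H$ acts trivially on $X$, then $H^{\flat}$ is metabelian or equal to
$V$. Hence $L(V)\leq4\kappa\Lambda L(H)$.
\end{itemize}

We write $H^{e}$ for the subgroup generated by the $e$th powers in $H$. What
matters in the next bound is that it is linear in $g$.

\begin{lemma}
\label{power}Let $H\in\NN$ with $H\neq V$, and let $e>1$ be a power of a prime
$p$. Then $H^{e}$ contains a non-trivial element of length at most
$(e\lambda)^{O(\mu)}gL(H)$, where $g=n(H^{e})/n(H)$.
\end{lemma}

\begin{proof}
As $H\neq V$, the group $H$ is not a $p$-group, so $H^{e}\in\NN$. It suffices to
find $z\in H$ of the stated length with $z^{e}\neq1$.

Let $\CC$ be the system of orbits of $H^{e}$. The group $H$ induces a $p$-group
on $\CC$, with orbits of size $g$. If the parts of $\CC$ are not single points,
let $\CC^{\prime}$ be a proper refinement with $\Gamma(\CC,\CC^{\prime})$
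primitive. Otherwise put $\CC^{\prime}=\Omega$, and regard $\Omega_{x}$ as the
set of members of $\CC^{\prime}$ inside $\{x\}$.

Suppose first that $H$ induces a $p$-group on $\CC^{\prime}$. Then
$\CC^{\prime}\neq\Omega$. On one $H$-orbit we can find an $H$-invariant
partition into $pg$ parts lying between $\CC$ and $\CC^{\prime}$. The group
$H^{e}$ acts non-trivially on these parts, so some element of $H$ has a cycle of
length $pe$ on them. By Lemma \ref{pgroup}, the same cycle occurs in an element
$z\in H$ of length at most $p^{2}egL(H)$.

Otherwise, the stabilizer in $H$ of some part of $\CC$ induces a group $J$, not a
$p$-group, on the members of $\CC^{\prime}$ inside that part. This stabilizer has
generators of length at most $2gL(H)$. Also $J$ has a metabelian normal subgroup
$J^{\ast}$ of index at most $D=\exp(\lambda^{3})$. Put $J_{i}=J^{(i)}J^{\ast}$.
By Proposition \ref{known}(iii), $J_{r}=J_{r+1}$ for some $r=O(\mu)$.

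Suppose that every word of length at most $4b(3e\log_{2}D)^{r}$ in our generators
has order dividing $e$ in $J$. We claim that, for $i\leq r$, the group $J_{i}$ is
generated by words of length at most $(3e\log_{2}D)^{i}$. If this holds for $i$,
then the abelian group $J_{i}/J_{i+1}$ has exponent dividing $e$. So it has
diameter at most $e\log_{2}D$, and Schreier's lemma gives the claim for $i+1$. In
particular $J/J_{r}$ is a $p$-group, and so $J_{r}$ is not.

If $J_{r}\neq J^{\ast}$, then $J_{r}$ has a non-abelian simple quotient, and some
word of length at most $b$ in its generators is not a $p$-element. If
$J_{r}=J^{\ast}$, then $J_{r}$ is metabelian, so some generator or some
commutator of two generators is not a $p$-element. Either conclusion contradicts
our supposition, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{fin}}

Fix $0<\eps<1$. We shall prove that $L(V)\leq N^{1+3\eps}$ for large $N$. This
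suffices: if $V$ is non-abelian, apply Lemma \ref{semi}(i) to $V$. Implied
constants may now depend on $\eps$, and $o(1)$ refers to $N\rightarrow\infty$.

We begin by choosing a normal subgroup $K$ whose generators are as short as
possible relative to its number of orbits. If its orbits are small, we are done.
If they are large, the minimality of $K$ first produces short elements with
non-trivial powers, and then forces certain induced groups to have large height.
At that point Proposition \ref{nonvan} lets us improve on $K$.

\subsection{An extremal subgroup}

Choose $K\in\NN$ to minimize
\[
\frac{\max\{L(K),\,N^{\eps}n(K)\}}{n(K)^{1+\eps}}.
\]
Put $n=n(K)$ and $L_{0}=\max\{L(K),N^{\eps}n\}$. Comparison with $Q$ gives
$L_{0}\leq N^{\eps}n^{1+\eps}\leq N^{1+2\eps}$.

Let $\NN_{K}=\{H\in\NN:H\leq K\}$, and define the \emph{cost} of $H\in\NN_{K}$
to be $c(H)=\max\{1,L(H)/L_{0}\}$. Then
\begin{equation}
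c(H)\geq\left(n(H)/n\right)^{1+\eps}\quad\forall H\in\NN_{K}. \label{extremal}
\end{equation}
Indeed, if $g=n(H)/n>1$ then $\max\{L(H),N^{\eps}gn\}\geq g^{1+\eps}L_{0}$, while
$N^{\eps}gn\leq gL_{0}$.

Let $\B_{0},\B_{1},\ldots,\B_{t}$ be a maximal chain of systems, running from the
orbits of $K$ to the partition into points. Put $m_{i}=|\B_{i}|/n$. By
(\ref{extremal}), for $H\in\NN_{K}$,
\begin{equation}
H\text{ fixes }\B_{i}\quad\Longrightarrow\quad c(H)\geq m_{i}^{1+\eps}.
\label{fix}
\end{equation}
Applying $\flat$ to $K$ a total of $i$ times gives a group of cost at most
$\Lambda^{i}$ that fixes $\B_{i}$. Hence
\begin{equation}
2^{i}\leq m_{i}\leq\Lambda^{i}, \label{size}
\end{equation}
and $L(V)\leq4\kappa\Lambda^{t+1}L_{0}$. If $t<\mu^{31}$, this is at most
$N^{1+3\eps}$, as required.

We therefore \emph{assume that} $t\geq\mu^{31}$, and seek a contradiction. Note
that $c(V)\geq2^{t}$ by (\ref{fix}). So a group $H\in\NN_{K}$ with
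$\log c(H)=O(\mu^{30})$ is different from $V$.

Fix an orbit of $K$ on $X$, and let $\Delta_{i}$ be the set of parts of $\B_{i}$
inside it. Write $H|\Delta_{i}$ for the group induced on $\Delta_{i}$ by
$H\in\NN_{K}$. As $Q$ is transitive, $H|\Delta_{i}=1$ if and only if $H$ fixes
$\B_{i}$.

\begin{lemma}
\label{free}Let $i\leq\mu^{31}$ and $H\in\NN_{K}$. Then $H|\Delta_{i}$ has a
normal generating set whose members are induced by elements of $H$ of length at
most $3c(H)L_{0}$.
\end{lemma}

\begin{proof}
The stabilizer of $\Delta_{i}$ in $Q$ has index $n$, so it has generators of
length at most $2n$. By (\ref{size}) and Proposition \ref{known}(ii), every
permutation it induces on $\Delta_{i}$ is induced by an element of length at most
$2n\exp(\mu^{O(1)})\leq N^{\eps}n\leq L_{0}$. Conjugate the generators of $H$ and
their inverses by these elements.
\end{proof}

\subsection{Powers and height}

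\begin{lemma}
\label{short}Let $H\in\NN_{K}$ with $\log c(H)\leq\mu^{30}$, and let $e>1$ be a
prime power with $\log e\leq\mu^{29}$. Then there exists $z\in H$ with
$z^{e}\neq1$ and $|z|\leq\mu^{O(1)}c(H)L_{0}$.
\end{lemma}

\begin{proof}
Neither $H$ nor $H^{\prime}$ is equal to $V$. Put $M=(H^{\prime})^{e}$ and
$g=n(M)/n$. Apply Lemma \ref{power} to $H^{\prime}$ and take a normal closure.
This gives a member of $\NN_{K}$ inside $M$ of cost at most
$\exp(O(\mu^{30}))g$. By (\ref{extremal}) this cost is at least $g^{1+\eps}$, so
$\log g=O(\mu^{30})$.

Let $i=\mu^{31}$. Then $g<m_{i}$, so $M$ does not fix $\B_{i}$. Thus the derived
group of $S=H|\Delta_{i}$ has an element with a cycle whose length does not
divide $e$. Take the normal generating set of $S$ given by Lemma \ref{free}. If
$S$ is soluble, apply Lemma \ref{few}(ii) to this cycle, noting that
$\log m_{i}\leq\mu^{34}$. If $S$ is insoluble, Lemma \ref{simple} applied to a
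suitable quotient gives a product of at most $4b$ generators whose order does not
divide $e$.
\end{proof}

\begin{lemma}
\label{height}Let $i=\mu^{26}$, and let $H\in\NN_{K}$ with
$\log c(H)\leq\mu^{8}$. Then $h(H|\Delta_{i})>\mu^{22}$.
\end{lemma}

\begin{proof}
Suppose not. Taking successive nilpotent or semisimple residuals, we obtain
normal subgroups $H=M_{0}\geq\cdots\geq M_{h}$ of $Q$, with $h\leq\mu^{22}$, such
that each factor is nilpotent or semisimple and $M_{h}$ fixes $\B_{i}$. Let
$\CC_{j}$ be the system obtained by merging the parts of $\B_{i}$ in each
$M_{j}$-orbit. Then $H$ fixes $\CC_{0}$, and $\CC_{h}=\B_{i}$. The group
$\Gamma_{j}=\Gamma(\CC_{j},\CC_{j+1})$ has a transitive normal subgroup that is
an image of $M_{j}/M_{j+1}$. If $q_{j}$ denotes its degree, then
$\prod q_{j}\leq m_{i}\leq\exp(\mu^{29})$.

We construct $H=H_{0}\geq H_{1}\geq\cdots\geq H_{h}$ in $\NN_{K}$ such that
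$H_{j}$ fixes $\CC_{j}$ and
\begin{equation}
c(H_{j+1})\leq\Lambda^{2}q_{j}^{1+\eps/2}c(H_{j}). \label{step}
\end{equation}
The estimates will show, inductively, that every group met on the way has
$\log c\leq\mu^{8}+2\mu^{25}+2\mu^{29}\leq\mu^{30}$. So each is different from
$V$, and Lemma \ref{short} applies to it.

If $M_{j}/M_{j+1}$ is semisimple, Lemma \ref{transnormal}(i) allows us to take
$H_{j+1}=H_{j}^{\flat}$. Suppose it is nilpotent, and write
$q_{j}=\prod p^{a_{p}}$. By Lemma \ref{transnormal}(ii), within each part of
$\CC_{j}$ the group $H_{j}^{\flat}$ induces a subgroup of a transitive nilpotent
group of degree $q_{j}$. So it induces a nilpotent group on $\CC_{j+1}$, whose
Sylow $p$-subgroup has exponent dividing $p^{a_{p}}$ and derived length at most
$a_{p}$.

Pass to the $\mu$th derived group of $H_{j}^{\flat}$. This multiplies the cost by
at most $(4\kappa)^{\mu}\leq\Lambda$, and removes from the induced group all
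primes with $a_{p}\leq\mu$. For each remaining prime $p$ in turn, apply Lemma
\ref{short} to the current group with $e=p^{a_{p}}$, and replace that group by
the normal closure of $z^{e}$. This removes $p$ from the induced group. It
multiplies the cost by at most $e\mu^{O(1)}$, which is less than $e^{1+\eps/2}$
because $e>2^{\mu}$. The resulting group $H_{j+1}$ fixes $\CC_{j+1}$ and
satisfies (\ref{step}).

Now $H_{h}$ fixes $\B_{i}$, and $c(H_{h})\leq\exp(3\mu^{25})m_{i}^{1+\eps/2}$.
Since $m_{i}\geq2^{\mu^{26}}$, this contradicts (\ref{fix}).
\end{proof}

\subsection{Cycle lengths, and the contradiction}

Put $r=\mu^{4}$, $m=m_{r}$ and $\eta=\eps/(2c_{0})$. By (\ref{size}) we have
$2^{\mu^{4}}\leq m\leq\exp(\mu^{7})$. In particular $\Lambda=m^{o(1)}$.

\begin{lemma}
\label{key}Let $i<i^{\prime}\leq r$ with $m_{i^{\prime}}/m_{i}\leq m^{\eta}$.
Suppose that $H\in\NN_{K}$ fixes $\B_{i}$ and that $c(H)\leq m^{2}$. Then some
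$H_{1}\in\NN_{K}$ fixes $\B_{i^{\prime}}$ and satisfies
\[
c(H_{1})\leq m^{o(1)}\left(c(H)+m^{1+\eps/2}\right).
\]
\end{lemma}

\begin{proof}
By Corollary \ref{exp}(i), the exponent of $\Gamma(\B_{0},\B_{i})$ is at most
$m^{c_{0}}$. It therefore has $m^{o(1)}$ divisors. List those not exceeding $m$
as $\ell_{1},\ldots,\ell_{k}$, with repetitions so that $k=2^{j}=m^{o(1)}$. Every
cycle length of every element of $K$ on $\B_{i}$ occurs in this list.

Let $f$ be the exponent of $\Gamma(\B_{i},\B_{i^{\prime}})$. Corollary
\ref{exp}(i) gives $f\leq m^{\eps/2}$. Put $e_{\nu}=\ell_{\nu}f$, so that
$e_{\nu}\leq m^{1+\eps/2}$.

Let $\Delta=\Delta_{\mu^{26}}$. We apply Proposition \ref{nonvan} with
$S=K|\Delta$, $R=H|\Delta$ and $E=m^{2}$, using the normal generating sets of
Lemma \ref{free}. Its hypothesis holds by Lemma \ref{height}, since
$\log c(H)\leq2\mu^{7}$ and $c_{1}\log^{3}E=O(\mu^{21})$. Lifting to $Q$, we
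obtain $z\in K$ and $a_{\nu},u_{\nu}\in H$ with
\[
|z|\leq\mu^{O(1)}L_{0},\qquad|a_{\nu}|,\ |u_{\nu}|\leq k\mu^{O(1)}c(H)L_{0},
\]
such that
\[
w=\delta_{j}(v_{1},\ldots,v_{k})\neq1,\qquad\text{where }
v_{\nu}=[a_{\nu},z^{e_{\nu}}]^{u_{\nu}}\in H.
\]
The word $\delta_{j}$ has length $k^{2}$, so
$|w|\leq m^{o(1)}(c(H)+m^{1+\eps/2})L_{0}$.

Let $B$ be any part of $\B_{i}$. Its cycle under $z$ has length $\ell_{\nu}$ for
some $\nu$. Then $z^{\ell_{\nu}}$ stabilizes $B$, and so $z^{e_{\nu}}$ stabilizes
every part of $\B_{i^{\prime}}$ inside $B$. Since $H$ stabilizes $B$, all of
$v_{1},\ldots,v_{k}$ permute these parts, and $v_{\nu}$ permutes them trivially.
Hence so does $w$. Thus $w$ fixes $\B_{i^{\prime}}$, and we take $H_{1}$ to be
its normal closure.
\end{proof}

We can now finish the proof. Start with $H=K$ and $i=0$, and repeat the following
two moves until $i=r$. First apply Lemma \ref{key} with $i^{\prime}$ as large as
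possible, omitting this move if no $i^{\prime}$ is admissible. Then, unless
$\B_{r}$ has been reached, apply $\flat$ to advance by one more system.

Each complete round multiplies $m_{i}$ by more than $m^{\eta}$, so there are at
most $1+1/\eta$ rounds. This bound is independent of $N$. Hence every group
produced has cost at most $m^{1+\eps/2+o(1)}$, and in particular the hypothesis
$c(H)\leq m^{2}$ of Lemma \ref{key} always holds. The last group fixes $\B_{r}$,
so by (\ref{fix}) its cost is at least $m^{1+\eps}$. For large $N$ this is a
contradiction, and Theorem \ref{fin} is proved.

\bigskip

\begin{center}
{\Large References}
\end{center}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

[1] L. Babai, P. J. Cameron and P. P. P\'{a}lfy, On the orders of primitive
groups with restricted nonabelian composition factors, \emph{J. Algebra}
\textbf{79} (1982), 161--168.

[2] L. Babai and \'{A}. Seress, On the diameter of permutation groups,
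\emph{European J. Combin.} \textbf{13} (1992), 231--243.

[3] K. Bou-Rabee and D. B. McReynolds, Asymptotic growth and least common
multiples in groups, \emph{Bull. London Math. Soc.} \textbf{43} (2011),
1059--1068.

[4] S. Eberhard and E. Maini, The growth of residually soluble groups,
arXiv:2511.07018.

[5] S. Eberhard, E. Maini, L. Sabatini and G. Tracey, Diameter bounds for
arbitrary finite groups and applications, arXiv:2604.15303.

[6] S. P. Glasby, The composition and derived lengths of a soluble group,
\emph{J. Algebra} \textbf{120} (1989), 406--413.

[7] R. I. Grigorchuk, Degrees of growth of finitely generated groups and the
theory of invariant means, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{48}
(1984), 939--985.

[8] R. I. Grigorchuk, On the Hilbert--Poincar\'{e} series of graded algebras
associated with groups, \emph{Mat. Sb.} \textbf{180} (1989), 207--225.

[9] R. I. Grigorchuk, On the Gap Conjecture concerning group growth,
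\emph{Bull. Math. Sci.} \textbf{4} (2014), 113--128.

[10] R. I. Grigorchuk, On the reduction of GAP Conjecture to certain classes of
groups and around, arXiv:2611.16279.

[11] M. Gromov, Groups of polynomial growth and expanding maps,
\emph{Publ. Math. IH\'{E}S} \textbf{53} (1981), 53--78.

[12] F. Gross, The 2-length of a finite solvable group, \emph{Pacific J. Math.}
\textbf{15} (1965), 1221--1237.

[13] R. M. Guralnick and G. Navarro, Squaring a conjugacy class and cosets of
normal subgroups, \emph{Proc. Amer. Math. Soc.} \textbf{144} (2016), 1939--1945.

[14] P. Hall and G. Higman, On the $p$-length of $p$-soluble groups and reduction
theorems for Burnside's problem, \emph{Proc. London Math. Soc.} (3) \textbf{6}
(1956), 1--42.

[15] I. M. Isaacs, W. M. Kantor and N. Spaltenstein, On the probability that a
group element is $p$-singular, \emph{J. Algebra} \textbf{176} (1995), 139--181.

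[16] T. M. Keller, A linear bound for $\rho(n)$, \emph{J. Algebra} \textbf{178}
(1995), 643--652.

[17] E. I. Khukhro and P. Shumyatsky, Nonsoluble and non-$p$-soluble length of
finite groups, \emph{Israel J. Math.} \textbf{207} (2015), 507--525.

[18] G. Kozma and A. Thom, Divisibility and laws in finite simple groups,
\emph{Math. Ann.} \textbf{364} (2016), 79--95.

[19] A. Lubotzky and A. Mann, On groups of polynomial subgroup growth,
\emph{Invent. Math.} \textbf{104} (1991), 521--533.

[20] A. Lucchini, F. Menegazzo and M. Morigi, On the number of generators and
composition length of finite linear groups, \emph{J. Algebra} \textbf{243}
(2001), 427--447.

[21] J. Milnor, Growth of finitely generated solvable groups,
\emph{J. Differential Geom.} \textbf{2} (1968), 447--449.

[22] L. Pyber and D. Segal, Finitely generated groups with polynomial index
growth, \emph{J. reine angew. Math.} \textbf{612} (2007), 173--211.

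[23] D. Segal, Closed subgroups of profinite groups,
\emph{Proc. London Math. Soc.} (3) \textbf{81} (2000), 29--54.

[24] J. S. Wilson, On the growth of residually soluble groups,
\emph{J. London Math. Soc.} (2) \textbf{71} (2005), 121--132.

[25] J. S. Wilson, The gap in the growth of residually soluble groups,
\emph{Bull. London Math. Soc.} \textbf{43} (2011), 576--582.

[26] J. A. Wolf, Growth of finitely generated solvable groups and curvature of
Riemannian manifolds, \emph{J. Differential Geom.} \textbf{2} (1968), 421--446.

\endgroup

\end{document}
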